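# The optimal rate of convergence of TASEP to the KPZ fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matetski, Quastel and Remenik proved that TASEP converges to the KPZ fixed point. We prove that at TASEP time $T$ the error is $O(T^{-1/3})$ for every initial profile in their state space, with no regularity assumption. At a fixed time the bound holds for arbitrary barriers, so it does not depend on the number of points observed. It also holds for joint laws at distinct times. The exponent is optimal for every initial profile. As a by-product we obtain a multi-time formula for the KPZ fixed point with non-compactly supported initial data.

## 1. Results

A *height function* is a map $h:\mathbb Z\to\mathbb Z$ with increments $\pm1$ and $h(x)\equiv x \pmod 2$, interpolated linearly. In TASEP each local maximum of $h_t$ becomes a local minimum at rate 1. Put
$$\mathfrak h^\varepsilon(t,x)=\varepsilon^{1/2}\big[h_{2\varepsilon^{-3/2}t}(2\varepsilon^{-1}x)+\varepsilon^{-3/2}t\big].$$
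Let UC be the set of upper semicontinuous $\mathfrak h_0:\mathbb R\to[-\infty,\infty)$, not identically $-\infty$, that satisfy for some $B\ge1$
$$\mathfrak h_0(x)\le B(1+|x|).\tag{1.1}$$

**Previous work.** The main theorem of [MQR] (Theorems 3.8 and 3.13) says that if $\mathfrak h^\varepsilon(0,\cdot)\to\mathfrak h_0$ in UC, then $\mathfrak h^\varepsilon$ converges in law, jointly at finitely many times, to the KPZ fixed point $\mathfrak h$ started from $\mathfrak h_0$. This has been extended to convergence to the directed landscape [DV] and to other models, for example in [NQR, QS, ACH]. These theorems give no rate.

The rates I know of concern one-point laws for special data. For step data the law is that of the top eigenvalue of a complex Wishart matrix, and El Karoui [EK] proved an error $O(\varepsilon)$ at suitably centred lattice heights. Ferrari and Frings [FF] computed the first correction for step and alternating data. I know of no earlier rate for general initial data, even at one point.

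Multi-time formulas for $\mathfrak h$ with deterministic data are known for narrow wedge [JR, Liu], flat [Liu] and compactly supported profiles [LL]. Liao and Liu [LL] leave the non-compact case open.

**New results.** Given $\mathfrak h_0\in$ UC, start TASEP from the lowest height function with $\mathfrak h^\varepsilon(0,\cdot)\ge\mathfrak h_0$. The profile $\mathfrak h_0$ may depend on $\varepsilon$. In particular it may be any rescaled height function satisfying (1.1), and then both processes start from the same profile.

Throughout, (1.1) is assumed, $C$ denotes constants depending only on $B$, and $\varepsilon\le\varepsilon_0(B)$.

**Theorem 1.** For every $t\in[1/B,B]$ and every function $g:[-B,B]\to[-B,\infty]$,
$$\big|\mathbb P\big(\mathfrak h^\varepsilon(t,\cdot)\le g\text{ on }[-B,B]\big)-\mathbb P\big(\mathfrak h(t,\cdot)\le g\text{ on }[-B,B]\big)\big|\le C\varepsilon^{1/2}.$$

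Taking $g$ finite at $m$ points gives the $m$-point distribution functions, with $C$ independent of $m$.

**Theorem 2.** Let $0=t_0<t_1<\dots<t_m\le B$ with $t_\ell-t_{\ell-1}\ge 1/B$, and let $x_\ell,a_\ell\in[-B,B]$. Then
$$\big|\mathbb P\big(\mathfrak h^\varepsilon(t_\ell,x_\ell)\le a_\ell\ \forall\ell\big)-\mathbb P\big(\mathfrak h(t_\ell,x_\ell)\le a_\ell\ \forall\ell\big)\big|\le C\varepsilon^{1/2}.$$

*The rate is optimal for every $\mathfrak h_0$.* Fix $t$ and enlarge $B$ so that $\mathbb P(|\mathfrak h(t,0)|<B)\ge\frac12$. The distribution function of $\mathfrak h(t,0)$ is continuous, while that of $\mathfrak h^\varepsilon(t,0)$ is constant on intervals of length $2\varepsilon^{1/2}$. So for small $\varepsilon$ they differ by at least $\varepsilon^{1/2}/(8B)$ somewhere in $[-B,B]$.

For sparse lattice data the error is smaller. This extends the second-order accuracy seen in [EK] to several points and times. A *lattice point* at time $t$ is a possible vertex of the graph of $\mathfrak h^\varepsilon(t,\cdot)$.

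**Theorem 3.** Suppose the finite part of the graph of $\mathfrak h_0$ consists of lattice points of $[-B,B]^2$ whose abscissae are at least $1/B$ apart. In Theorem 1 assume the same of $g$. In Theorem 2 assume that each $(x_\ell,a_\ell)$ is a lattice point. Then both bounds improve to $C\varepsilon$.

**Theorem 4.** For every $\mathfrak h_0\in$ UC and all $0<t_1<\dots<t_m$, the probability $\mathbb P(\mathfrak h(t_\ell,x_\ell)\le a_\ell\ \forall \ell)$ is given by the absolutely convergent formula of Section 6.5.

I do not prove uniformity as the barrier tends to $-\infty$. Theorems 2 and 4 require distinct times.

**Method.** The initial data enter the exact formulas only through the maximum of a random walk plus an arbitrary function. A Komlós–Major–Tusnády coupling with Brownian motion would lose a logarithm. Instead we show that the walk is not exceptional near its maximiser, whatever the function (Section 4). This lets us thin the profile to a Hölder one and then interpolate between the walk and Brownian motion (Section 5). Non-compact data are handled by putting different parts of the kernel on different contours (Section 6).

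Section 2 adapts known ideas: Schütz's determinant [Sch], the hitting representation of [MQR], its Laplace-variable form [Liu, LL], and walks with exponential steps, which I recall from work of X. Zhang [Zha].

**Quoted results.** Besides the theorem of [MQR] and Liu's formula (Section 2.3), we use the following.

* **(Q1)** Under the basic coupling, TASEP started from a maximum of height functions is the maximum of the corresponding evolutions [Sep].
* **(Q2)** The last passage time $\mathsf T$ of an $m\times n$ array of standard exponential weights satisfies $\mathbb Ee^{(w-z)\mathsf T}\le (w/z)^m\big(\frac{1-z}{1-w}\big)^n$ for $0<z<w<1$. This follows from Rains's identity [EJS, Prop. 2.1] by deleting the boundary weights.
* **(Q3)** One can realise $\mathfrak h(t,x')=\sup_x[\mathfrak h_0(x)+\mathcal L(x,0;x',t)]$, where $\mathcal L$ is the directed landscape, a continuous field [NQR, DV]. For $|x'|\le B$ and $t\in[1/B,B]$,
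$$\mathcal L(x,0;x',t)\le-(x-x')^2/t+\mathfrak C\log^2(2+|x|),$$
where $\mathbb P(\mathfrak C>r)\le Ce^{-r^{3/2}/C}$ [DOV, Cor. 10.7].
* **(Q4)** A log-concave density on $\mathbb R$ with variance $v$ is at least $1/(8\sqrt v)$ at its mean [LV, Lemma 5.5].

## 2. Exact formulas

This section uses unscaled coordinates.

### 2.1 The kernel

For $p=(x,y)$ let $U(p)=(x+y)/2$ and $D(p)=(x-y)/2$. Lattice points are those with $U,D\in\mathbb Z$. An up-step of a height function increases $U$ by one, and a down-step increases $D$ by one. Put $e_\eta(p)=(1+\eta)^{U(p)}(1-\eta)^{D(p)}$.

A *chain* is a finite nonempty set $F=\{p_1,\dots,p_n\}$ of lattice points on the graph of some height function, listed from left to right. It generates the height function $h^F(x)=\max_i(y_i-|x-x_i|)$.

Let $\Gamma_1,\Gamma_2$ be independent two-sided standard gamma processes. Put $X_i=\Gamma_1(U(p_i))-\Gamma_2(D(p_i))$ and $M=\max_iX_i$. For $i<j$ and $|\operatorname{Re}\eta|<1$,
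$$\mathbb Ee^{-\eta(X_j-X_i)}=e_\eta(p_i)/e_\eta(p_j).\tag{2.1}$$
Define
$$\Phi_F(\xi,\eta)=\mathbb Ee^{\xi(M-X_1)+\eta(M-X_n)},\qquad A_F(\xi,\eta)=\frac{e_\eta(p_n)}{e_{-\xi}(p_1)}\,\frac{\Phi_F(\xi,\eta)}{\xi+\eta}.\tag{2.2}$$
The variable $M-X_1$ is at most an increment of $\Gamma_1$, and $M-X_n$ is at most an increment of $\Gamma_2$. So $\Phi_F$ is holomorphic for $\operatorname{Re}\xi,\operatorname{Re}\eta<1$.

Let $k_0=D(p_1)$. For each $k>k_0$, one down-step of $h^F$ ends at $(U,D)=(u_k,k)$, where $u_k=\max\{U(p):p\in F,\ D(p)<k\}$. Put $\phi_k(\eta)=(1+\eta)^{-u_k}(1-\eta)^{-k}$. Write $\oint$ for $\frac1{2\pi i}$ times the clockwise integral over $|\eta-1|=\frac12$.

**Lemma 5.**

(a) $\Phi_F$ is a polynomial of degree at most $x_n-x_1$ in each of $\frac{1+\xi}{1-\xi}$ and $\frac{1+\eta}{1-\eta}$.

(b) $(1-\eta)^{-k_0}A_F(\xi,\eta)$ is holomorphic at $\eta=1$.

(c) $\oint A_F(\xi,\eta)\phi_k(\eta)\,d\eta=\phi_k(-\xi)$ for $k>k_0$, $\operatorname{Re}\xi>0$, $\xi\ne1$.

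*Proof.* Between consecutive points of $F$, the path $h^F$ first descends and then ascends. So adding to $F$ points of the graph of $h^F$ does not change $M$, and by (2.1) it does not change $A_F$. We may thus assume that consecutive points of $F$ are neighbours.

Let $F_r=\{p_1,\dots,p_r\}$, $M_r=\max_{i\le r}X_i$ and $\xi,\eta\in(0,1)$. Then
$$A_{F_r}=\frac{e_\eta(p_r)}{e_{-\xi}(p_1)}\,\mathbb E\int_{-\infty}^{M_r}e^{\xi(c-X_1)+\eta(c-X_r)}dc .$$
By (2.1), the levels $c<M_r$ contribute exactly $A_{F_r}$ to $A_{F_{r+1}}$. A level $c\ge M_r$ contributes only if the next step is an up-step that crosses $c$. The overshoot is then a standard exponential, so the contribution depends on $\eta$ only through $e_\eta(p_{r+1})/(1+\eta)=e_\eta(p_r)$. Hence, for some functions $\alpha_r$,
$$A_{F_1}=\frac{e_\eta(p_1)}{e_{-\xi}(p_1)(\xi+\eta)},\qquad A_{F_{r+1}}=A_{F_r}+\alpha_r(\xi)e_\eta(p_r).\tag{2.3}$$
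So $\Phi_F$ is rational in $\eta$ and bounded at infinity, with poles of order at most $n-1$ at $\pm1$. It is holomorphic at $-1$. This gives (a) in $\eta$, and reflecting the chain gives it in $\xi$. Part (b) follows from (2.3).

For (c), extend $F$ to the right if necessary, so that the $k$th down-step ends at some $p_r$. Then $\phi_k=1/e_\eta(p_r)$. By (2.3), $(A_F-A_{F_r})\phi_k$ is a polynomial in $\eta$. Also $\Phi_{F_r}=\Phi_{F_{r-1}}/(1-\eta)$ vanishes at $\eta=\infty$. The integral is therefore the residue of $A_{F_r}\phi_k$ at $\eta=-\xi$. By (2.1) this residue is $\Phi_{F_r}(\xi,-\xi)/e_{-\xi}(p_1)=1/e_{-\xi}(p_r)$. The identity extends from $\xi\in(0,1)$ by rationality. ∎

### 2.2 One time

For a chain $G$, write $h\le G$ if $h(x)\le y$ for all $(x,y)\in G$. The set $-G$ is also a chain.

**Proposition 6.** For TASEP started from $h^F$,
$$\mathbb P(h_t\le G)=\sum_{n\ge0}\frac{(-1)^n}{n!^2}\oint\!\cdots\!\oint\det[A_F(\xi_i,\eta_j)]_{1}^n\,\det[A_{-G}(\xi_i,\eta_j)]_1^n\prod_{i=1}^ne^{-t(\xi_i+\eta_i)/2}d\xi_i\,d\eta_i.\tag{2.4}$$

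*Proof.* Under the dynamics $u_k$ decreases by one at rate 1, unless $u_k=u_{k-1}$. Let $k_1=\max_GD$ and $v_k=\min\{U(q):q\in G,\ D(q)\ge k\}$. The event is $\{u_k(t)\le v_k\text{ for }k_0<k\le k_1\}$. We claim that its probability is $\det\mathsf Z$, where
$$\mathsf Z_{jk}=\frac1{2\pi i}\int_{|w|=2}w^{v_j-u_k}(w-1)^{j-k-1}e^{t(w-1)}dw,\qquad k_0<j,k\le k_1 .$$

The $t$-derivative of column $k$ equals its change under $u_k\mapsto u_k-1$. When $u_k=u_{k-1}$, this change is column $k-1$. So $\det\mathsf Z$ solves the backward equation.

At $t=0$, if $u\le v$ the matrix is triangular with unit diagonal. If $u_i>v_i$, all entries with $j\le i\le k$ vanish, so the determinant is zero. Finally, $\det\mathsf Z$ grows at most exponentially in $u$, and the number of jumps has Poisson tails. The claim follows.

By Andréief's identity, the right side of (2.4) is $\det(I-K)$ on $L^2$ of the circle, where
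$$K\phi(\eta)=e^{-t\eta/2}\oint d\xi\,A_{-G}(\xi,\eta)e^{-t\xi/2}\oint d\eta'A_F(\xi,\eta')\phi(\eta').$$
Let $\mathcal V_k$ be $(1-\eta)^{-k}$ times the functions holomorphic on the closed disc. By Lemma 5(b), $K$ maps into $\mathcal V_{k_1}$ and annihilates $\mathcal V_{k_0}$. If $k_1\le k_0$, then $K^2=0$ and both sides of (2.4) equal 1. Otherwise the determinant can be computed on $\mathcal V_{k_1}/\mathcal V_{k_0}$, which has basis $(\phi_k)_{k_0<k\le k_1}$.

Let $\psi_j=(1+\eta)^{v_j}(1-\eta)^{j-1}$. These are the functions of Lemma 5(c) for the chain $-G$. For $k_0<j\le k_1$ the functional $\lambda_j(\phi)=\oint\psi_j\phi\,e^{t\eta/2}d\eta$ vanishes on $\mathcal V_{k_0}$. The matrix $\lambda_j(\phi_k)$ is triangular with diagonal entries $2^{v_k-u_k}e^{t/2}$.

Applying Lemma 5(c) twice gives
$$\lambda_j(K\phi_k)=\oint\psi_j(-\xi)\phi_k(-\xi)e^{-t\xi/2}d\xi=\operatorname{Res}_{\eta=-1}\psi_j\phi_ke^{t\eta/2}.$$
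Substituting $\eta=2w-1$,
$$\lambda_j((I-K)\phi_k)=-(\operatorname{Res}_{1}+\operatorname{Res}_{-1})\,\psi_j\phi_ke^{t\eta/2}=e^{t/2}2^{v_j-u_k}(-2)^{j-k}\mathsf Z_{jk}.$$
Dividing the determinants of the two matrices gives $\det(I-K)=\det\mathsf Z$. ∎

### 2.3 Several times

Let $0=t_0<t_1<\dots<t_m$ and $q_0=0$. Let $q_1,\dots,q_m$ be lattice points with $D(q_\ell)>k_0$. Put
$$V_\ell(\xi,\eta)=e^{-(t_\ell-t_{\ell-1})(\xi+\eta)/2}\,e_\eta(q_{\ell-1}-q_\ell)/e_{-\xi}(q_{\ell-1}-q_\ell).$$

Take equally oriented circles around 1 in the right half-plane, nested from outside to inside as
$$\Sigma_m^{\rm out},\dots,\Sigma_2^{\rm out},\ \Sigma_1,\ \Sigma_2^{\rm in},\dots,\Sigma_m^{\rm in}.$$
Let $\mu_1=\frac{d\eta}{2\pi i}$ on $\Sigma_1$. For $\ell\ge2$ let $\mu_\ell$ be $\frac{1}{1-z_{\ell-1}}\frac{d\eta}{2\pi i}$ on $\Sigma^{\rm in}_\ell$ and $\frac{-z_{\ell-1}}{1-z_{\ell-1}}\frac{d\eta}{2\pi i}$ on $\Sigma_\ell^{\rm out}$. Write $\operatorname{Cau}(w;w')=\det[1/(w_i-w'_j)]$. Then
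$$\begin{aligned}\mathbb P(h_{t_\ell}\le q_\ell\ \forall\ell)=&\int_{|z_\ell|=1/2}\ \prod_{\ell<m}\frac{dz_\ell}{2\pi i z_\ell(1-z_\ell)}\sum_{\mathbf n\in\mathbb Z_{\ge0}^m}\frac{\prod_{\ell<m}(1-z_\ell)^{n_\ell}(1-z_\ell^{-1})^{n_{\ell+1}}}{(n_1!\cdots n_m!)^2}\\&\times\int\det[A_F(\xi^1_i,\eta^1_j)]\prod_{\ell=1}^m\operatorname{Cau}(-\xi^\ell,\eta^{\ell+1};\eta^\ell,-\xi^{\ell+1})\prod_{\ell,i}V_\ell(\xi_i^\ell,\eta_i^\ell)\,d\mu_\ell(\xi^\ell_i)\,d\mu_\ell(\eta^\ell_i).\end{aligned}\tag{2.5}$$
Here $\xi^\ell,\eta^\ell$ are vectors of length $n_\ell$, and $n_{m+1}=0$.

This is the series form of [Liu, Theorem 2.1], for particles starting at $y_k=-u_k-k$, after a translation that makes $k_0=0$. Liu's variables are $u=-(1+\xi)/2$ and $v=(\eta-1)/2$, and his Vandermonde products are written here as Cauchy determinants. In that theorem the initial data may be encoded by any kernel $\mathrm{ch}(v,u)$ that is holomorphic inside the contours, except at $u=-1$, and satisfies
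$$\operatorname{Res}_{v=0}\ v^{-k}(v+1)^{y_k+k}\,\mathrm{ch}(v,u)=-u^{-k}(u+1)^{y_k+k}$$
for every particle $k$; see [Liu, §2.1.3] and [LL, §3.1]. By Lemma 5, $\mathrm{ch}=2A_F$ is such a kernel.

## 3. Scaling and an interpolating family

Put $\delta=\varepsilon^{1/2}$. From now on coordinates are rescaled: at time $t$, the point $(x,y)$ stands for $(2\delta^{-2}x,\ \delta^{-1}y-\delta^{-3}t)$. For $s>0$ let
$$Q_s(\eta)=-s^{-2}\log(1-s^2\eta^2),\qquad L_s(\eta)=s^{-1}\operatorname{artanh}(s\eta),\qquad W_s(\eta)=e^{s^{-2}(L_s(\eta)-\eta)}.$$
Their limits are $Q_0=\eta^2$, $L_0=\eta$ and $W_0=e^{\eta^3/3}$. Put $e^s_\eta(x,y)=e^{-xQ_s(\eta)+yL_s(\eta)}$ and $\rho=\max(|\xi|,|\eta|)$.

For $s>0$ and a $(2/s)$-Lipschitz function $f$, the *$s$-process along $f$* is
$$S(x)=s\,\Gamma_1\!\Big(\frac x{s^2}+\frac{f(x)}{2s}\Big)-s\,\Gamma_2\!\Big(\frac x{s^2}-\frac{f(x)}{2s}\Big)-f(x).$$
The $0$-process is two-sided Brownian motion with variance $2|x|$. In both cases $S$ has independent centred increments of variance $2\Delta x$. The increment of $f+S$ has cumulant generating function
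$$\Lambda(\theta)=\Delta x\,Q_s(\theta)+\Delta f\,L_s(\theta).\tag{3.1}$$
Since $-\log(1-u)-u\le u^2$ for $|u|\le\frac12$, we have $\mathbb Ee^{\theta\Delta S}\le e^{2\theta^2\Delta x}$ for $|\theta|\le1/(2s)$. Doob's inequality then gives, for any interval $J$,
$$\mathbb Ee^{\theta\operatorname{osc}_JS}\le 8e^{8\theta^2|J|},\qquad 0\le\theta\le 1/(4s).\tag{3.2}$$

For $E\subset[x_-,x_+]\times\mathbb R$ bounded above, put $M_E=\sup_{(x,y)\in E}(y+S(x))$, with $M_\emptyset=-\infty$. When $s>0$, the set $E$ is always a finite subset of the graph of $f$, and $f(x_\pm)=0$. Define
$$w(c)=e^{\xi(c-S(x_-))+\eta(c-S(x_+))},\qquad T^s_E=\mathbb E\int_{-\infty}^{M_E}w(c)\,dc,\qquad A^s_E=e^{x_-Q_s(\xi)-x_+Q_s(\eta)}\,T^s_E.\tag{3.3}$$
By (3.1), $A_E^s$ does not depend on $x_\pm$ or $f$. Translating $E$ by $p$ multiplies it by $e^s_\eta(p)/e^s_{-\xi}(p)$. For a chain at time 0 we have $A^\delta_F(\xi,\eta)=\delta A_F(\delta\xi,\delta\eta)$, which also provides the analytic continuation of $A^\delta$.

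After the substitution $(\xi,\eta)\to(\delta\xi,\delta\eta)$, formulas (2.4) and (2.5) keep their form, with
$$A\to A^\delta,\qquad e_\eta\to e^\delta_\eta,\qquad e^{-t\eta/2}\to W_\delta(\eta)^t.\tag{3.4}$$

We need a bound on the $s$-derivative of the law of an increment.

**Lemma 7.** Let $s>0$, $x\ge16s^2$ and $s|y|\le x$. Let $\pi_s$ be the density with cumulant generating function $\Lambda=xQ_s+yL_s$. Then, with $Z=|z-y|/\sqrt x$,
$$|\partial_s\log\pi_s(z)|\le Cs\,(x^{-1}+|y|x^{-3/2})(1+Z)^6\qquad\text{for all }z\in\mathbb R.$$

*Proof.* We have $\Lambda'(\theta)=(2x\theta+y)/(1-s^2\theta^2)$. Choose $\theta\in(-1/s,1/s)$ with $\Lambda'(\theta)=z$, and put $\kappa=1-s^2\theta^2$ and $m=1-s|\theta|$. Then
$$|z-y|=|\theta|\,|2x+ys^2\theta|/\kappa\ge x|\theta|/\kappa.$$
Hence $|\theta|\le Z/\sqrt x$ and $1/\kappa\le1+s|\theta|/\kappa\le1+Z$.

On the segment from $0$ to $\zeta=\theta+iu$ we have $|1-s^2v^2|\ge\kappa$. So
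$$|\partial_s\Lambda(\zeta)|=\Big|\int_0^\zeta\frac{2sv^2(2xv+y)}{(1-s^2v^2)^2}dv\Big|\le Cs\kappa^{-2}\big(x|\zeta|^4+|y||\zeta|^3\big).\tag{3.5}$$

Tilt $\pi_s$ by $e^{\theta z}$. The result is the law of a difference of independent gamma variables, with scales $s/(1\mp s\theta)$ and shapes at least $x/(2s^2)\ge8$. It is log-concave, with mean $z$ and variance at most $2x/m^2$. By (Q4) its density at $z$ is at least $m/(C\sqrt x)$. By Bernoulli's inequality its characteristic function has modulus at most
$$(1+s^2u^2/m^2)^{-x/(4s^2)}\le\big(1+xu^2/(16m^2)\big)^{-4}.$$
Differentiating the Fourier inversion formula on the line $\operatorname{Re}\zeta=\theta$ gives
$$|\partial_s\log\pi_s(z)|\le\frac{C\sqrt x}{m}\int_{\mathbb R}|\partial_s\Lambda(\theta+iu)|\Big(1+\frac{xu^2}{16m^2}\Big)^{-4}du .$$
Substitute $u=mv/\sqrt x$ and use (3.5) with $|\zeta|\le(Z+|v|)/\sqrt x$. ∎

## 4. The process near its maximiser

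Let $0\le s\le\delta$, let $S$ be an $s$-process, and let $E$ be compact and nonempty (finite if $s>0$). Let $x^*$ be the leftmost abscissa at which $M_E$ is attained. For integers $r\ge0$ put
$$Y_r=(2^r\delta)^{-1}\sup_{|x-x^*|\le4^r\delta^2}|S(x)-S(x^*)| .$$

**Lemma 8.** $\mathbb P(Y_r\ge k)\le Ce^{-k/5}$, where $C$ is an absolute constant. In particular it does not depend on $E$ or $r$.

*Proof.* By scaling take $\delta=1$. Let $\mathcal I_r$ be the set of intervals $[n4^r,(n+1)4^r)$. For $I\in\mathcal I_r$, let $J=[\alpha,\beta]$ be the concentric interval of three times the length. Define
$$O_I=2^{-r}\operatorname{osc}_JS,\qquad \Delta_I=2^{-r}\big(M_E-M_{E\cap\{x\in I\}}\big),\qquad N_r(a)=\sum_{I\in\mathcal I_r}\mathbb P(\Delta_I\le a).$$
By (3.2), $\mathbb P(O_I\ge k)\le Ce^{-k/4}$. Fix an absolute constant $\lambda_0$ with $\mathbb P(O_I\le\lambda_0)\ge\frac12$.

For an $r_0$ chosen below, let $K=\sup_{r\ge r_0}N_r(1)$. This is finite because $E$ is bounded. The main point is that $K$ is bounded by an absolute constant. Each interval of $\mathcal I_{r+n}$ contains $4^n$ intervals of $\mathcal I_r$, so $N_r(2^n)\le4^nN_{r+n}(1)$. Therefore
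$$N_r(a)\le4a^2K\qquad(a\ge1,\ r\ge r_0).$$

Let $\Delta_I^\circ$ be $\Delta_I$ computed after setting all increments of $S$ inside $J$ to zero. It is independent of those increments, and $|\Delta_I-\Delta^\circ_I|\le O_I$. Hence $\mathbb P(\Delta_I^\circ\le a)\le2\,\mathbb P(\Delta_I\le a+\lambda_0)$.

Split according to $O_I\in[n,n+1)$. For integers $k\ge0$ and $r\ge r_0$ this gives
$$\sum_{I\in\mathcal I_r}\mathbb P(\Delta_I\le1,\ O_I\ge k)\le\sum_{n\ge k}Ce^{-n/4}\cdot2N_r(n+2+\lambda_0)\le C_1Ke^{-k/5}.\tag{4.1}$$
The constant $C_1$ does not depend on $r_0$. Fix an integer $k_*$ with $C_1e^{-k_*/5}\le\frac12$.

Consider the event
$$\mathcal B_I=\big\{\inf\nolimits_IS>\max(S(\alpha),S(\beta))+(k_*+1)2^r\big\}.$$
Apply the Berry–Esseen theorem to the two outer thirds of $J$, and (3.2) to the middle third. This yields absolute constants $r_0$ and $p_0>0$ with $\mathbb P(\mathcal B_I)\ge p_0$ for $r\ge r_0$.

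The event $\mathcal B_I$ is independent of $\Delta_I^\circ$. If it occurs and $\Delta^\circ_I\le k_*+1$, then $x^*\in J$. A point lies in at most four of the intervals $J$. So
$$\sum_I\mathbb P(\Delta_I\le1,\ O_I<k_*)\le\sum_I\mathbb P(\Delta_I^\circ\le k_*+1)\le4/p_0 .$$
Together with (4.1) this gives $K\le4/p_0+K/2$, that is, $K\le8/p_0$.

The interval $I$ containing $x^*$ has $\Delta_I=0$ and $O_I\ge Y_r$. So (4.1) proves the lemma for $r\ge r_0$. For $r<r_0$ use $Y_r\le2^{r_0}Y_{r_0}$. ∎

For $p=(x,y)$ and $p'=(x',y')$ put
$$d(p,p')=y-y'+\delta^{-1/3}|x-x'|^{2/3}.$$
This function satisfies the triangle inequality. Write $p\preceq p'$ if $d(p,p')\le9\delta$.

**Corollary 9.** If every $p\in E$ satisfies $p\preceq p'$ for some $p'\in E'$, then $\|(M_E-M_{E'})_+\|_2\le C\delta$.

*Proof.* Take $\delta=1$ and apply the hypothesis at the maximiser. Then
$$M_E-M_{E'}\le9+\sup_x\big(|S(x)-S(x^*)|-|x-x^*|^{2/3}\big)\le9+Y_0+\sum_{r\ge1}\big(2^rY_r-4^{2(r-1)/3}\big)_+ .$$
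Since $(u-v)_+\le u^5/v^4$, the $r$th term is at most $C2^{-r/3}Y_r^5$. Apply Lemma 8. ∎

## 5. The kernel estimate

### 5.1 Blocks

A *block system* is a family of closed sets $E_i\subset[i-1,i+2]\times(-\infty,B|i|+C]$, $i\in\mathbb Z$. Let $E_{i,j}=E_i\cup\dots\cup E_j$, which is empty if $i>j$. For a set function $u$ and $i\le j$, put
$$\square u=u(E_{i,j})-u(E_{i+1,j})-u(E_{i,j-1})+u(E_{i+1,j-1}),\qquad A^s_{ij}=\square A^s .$$
If only finitely many blocks are nonempty, telescoping gives
$$A^s_{\cup E_i}=\sum_{i\le j}A_{ij}^s.\tag{5.1}$$

Fix $i\le j$ and use (3.3) with $x_-=i-2$ and $x_+=j+3$. In this section $\operatorname{Re}\xi,\operatorname{Re}\eta\ge1$. When $0<s\le\delta$ we also assume $\rho\le\delta^{-3/4}$.

The function $\square\mathbf 1\{c<M\}$ vanishes unless $c<c^*:=\min(M_{E_i},M_{E_j})$. For $c<c^*$ we have $|w(c)|\le w^*e^{c-c^*}$, where
$$w^*=\exp\Big(\operatorname{Re}\xi\,\big(B|i|+C+\operatorname{osc}_{[i-2,i+3]}S\big)+\operatorname{Re}\eta\,\big(B|j|+C+\operatorname{osc}_{[j-2,j+3]}S\big)\Big).$$
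By (3.2),
$$|\square T^s|\le\|w^*\|_2\le\omega_{ij}:=\exp\big(B|i|\operatorname{Re}\xi+B|j|\operatorname{Re}\eta+C\rho^2\big).\tag{5.2}$$
In particular
$$|A^0_{ij}|\le\Omega_{ij}:=\exp\big(i\operatorname{Re}\xi^2-j\operatorname{Re}\eta^2\big)\,\omega_{ij}.\tag{5.3}$$
Constants and powers of $\rho$ will be absorbed into the term $C\rho^2$.

### 5.2 Discretisation and thinning

Let $\hat p$ be the lattice point obtained from $p$ by rounding $U$ up and $D$ down. A height function passes weakly above $p$ if and only if it passes weakly above $\hat p$. Also $|\hat x-x|\le\delta^2/2$ and $0\le\hat y-y\le2\delta$.

So the lowest height function above a compact set $H$ is the maximum of the wedges with tips $\hat p$, $p\in H$. The tips that lie on its graph form a chain generating it. We call this the *chain of $H$*.

Put $R=8\log(1/\delta)$. The next proposition holds for any vertical translate of the lattice.

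**Proposition 10.** Let $H$ be a nonempty compact subset of $\{|x|\le R,\ -R\le y\le B(1+|x|)\}$, and let $F$ be its chain. There are block systems with unions $F$ and $H$, defining $A^\delta_{ij}$ and $A^0_{ij}$ respectively, such that
$$|A^\delta_{ij}-A^0_{ij}|\le\delta\,\Omega_{ij}\qquad(\operatorname{Re}\xi,\operatorname{Re}\eta\ge1,\ \rho\le\delta^{-3/4}).$$

*Proof.* **Step 1: thinning.** Go through $F$ in order of decreasing height. Keep $p$ unless an already kept point $p'$ has $|x-x'|<16\delta^2$ or $d(p,p')<0$. Let $F'$ be the set of kept points. Any two of them satisfy
$$|x-x'|\ge16\delta^2,\qquad|y-y'|\le\delta^{-1/3}|x-x'|^{2/3}.\tag{5.4}$$

We have the following bounds.

* For $p\in H$: $d(p,\hat p)\le\delta$ and $d(\hat p,p)\le3\delta$.
* Each $\hat p$ lies under the wedge of some $p_1\in F$, and then $d(\hat p,p_1)\le\delta$.
* Each $p_1\in F$ has $d(p_1,p')\le16^{2/3}\delta\le7\delta$ for some $p'\in F'$.

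So every point of $H\cup F$ is $\preceq$ some point of $F'$.

Let $F'_i=F'\cap\{i\le x<i+1\}$. Let $F_i$ and $H_i$ consist of the points of $F$ and of $H$ that are $\preceq$ some point of $F_i'$. All heights are $O(R)$, so $p\preceq p'$ forces $|x-x'|\le1$. Thus $(F_i)$, $(H_i)$ and $(F_i')$ are block systems, with unions $F$, $H$ and $F'$.

Moreover $F'_i\subset F_i$. Each point of $F_i'$ is $\hat p$ for some $p\in H$, and then $p\in H_i$ and $\hat p\preceq p$. Hence Corollary 9 applies in both directions between corresponding unions of blocks of $F$ and $F'$, and of $H$ and $F'$.

Fix $i\le j$. We may assume that $F'_i$ and $F_j'$ are nonempty, since otherwise all the kernels with these indices vanish.

**Step 2: replacing $F$ and $H$ by $F'$.** Use the $\delta$-process along the polygon through $(x_-,0)$, $F_{i,j}$ and $(x_+,0)$. The functions $\square\mathbf 1\{c<M\}$ of the systems $(F_k)$ and $(F_k')$ are both supported where $|w(c)|\le w^*$. Their $L^1(dc)$ distance is at most a sum of four terms $|M_E-M_{E'}|$. By Cauchy–Schwarz, (5.2) and Corollary 9, the two values of $\square T^\delta$ differ by at most $\delta\omega_{ij}$.

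The same argument with Brownian motion compares $\square T^0$ for $(H_k)$ and $(F_k')$. It remains to prove that, for the system $(F'_k)$,
$$|\partial_s\square T^s|\le\omega_{ij}\qquad(0<s\le\delta).\tag{5.5}$$
Indeed, $T^s\to T^0$ as $s\to0$, by the central limit theorem and (3.2). So (5.5) gives $|\square T^\delta-\square T^0|\le\delta\omega_{ij}$. The exponents of the prefactors in (3.3) for $s=\delta$ and $s=0$ differ by at most $CR\delta^2\rho^4\le\min(\rho^2,\delta\rho^4)$. The proposition then follows.

**Step 3: the derivative.** List $(x_-,0)$, the points of $F'_{i,j}$, and $(x_+,0)$ as $p_0,\dots,p_{n+1}$. All pairs satisfy (5.4). Use the $s$-process along the polygon through these points, and put $X_k=y_k+S(x_k)$.

For $a<b$ define:

* $\ell_{ab}=(x_b-x_a)/\delta^2$;
* $Z_{ab}=|S(x_b)-S(x_a)|/(\delta\sqrt{\ell_{ab}})$;
* $\Lambda_{ab}$, the cumulant generating function of $X_b-X_a$;
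* $\sigma_{ab}$, the $s$-derivative of the log-density of $X_b-X_a$, evaluated at $X_b-X_a$.

Set $\sigma_{aa}=0$. By Lemma 7 and (5.4),
$$|\sigma_{ab}|\le C\delta^{-1}\ell_{ab}^{-5/6}(1+Z_{ab})^6.\tag{5.6}$$

Fourier inversion on $\operatorname{Re}\theta=\pm1/(2\delta)$ shows that these densities and their $s$-derivatives are $O(e^{-|z|/(2\delta)})$, locally uniformly in $s$. This justifies the differentiations below. For each of the four sets $E$ in $\square$,
$$\partial_sT^s_E=\sum_{k=0}^n\mathbb E\Big[\sigma_{k,k+1}\int_{-\infty}^{M_E}w(c)\,dc\Big].$$

For $c<M_E$, let $a(c)$ and $b(c)$ be the first and last index $k$ with $p_k\in E$ and $X_k>c$. In the $k$th term insert
$$1=\mathbf 1\{a(c)\le k\}+\mathbf 1\{b(c)>k\}-\mathbf 1\{a(c)\le k<b(c)\}.$$
The three resulting integrals are treated as follows.

* The integral $\int\mathbf 1\{a(c)\le k\}w\,dc$ is $e^{-\eta(X_{k+1}-X_k)}$ times a function of the other increments. So under the expectation $\sigma_{k,k+1}$ may be replaced by $\partial_s\Lambda_{k,k+1}(-\eta)$.
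* In the second integral it may likewise be replaced by $\partial_s\Lambda_{k,k+1}(\xi)$.
* The integral $\int\mathbf 1\{a(c)=a,\ b(c)=b\}w\,dc$ depends on the increments between $a$ and $b$ only through their sum. So $\sum_{a\le k<b}\sigma_{k,k+1}$ may be replaced by $\sigma_{ab}$.

Therefore $\partial_sT_E^s=\mathbb E\int w(c)J_E(c)\,dc$, where
$$J_E(c)=\mathbf 1\{c<M_E\}\big[\partial_s\Lambda_{a(c),n+1}(-\eta)+\partial_s\Lambda_{0,b(c)}(\xi)-\sigma_{a(c),b(c)}\big].$$

Now $J_E(c)$ depends on $E$ only through the set $\{p_k\in E:X_k>c\}$. So $\square J(c)=0$ for $c\ge c^*$, and we may restrict all four integrals to $c<c^*$.

By the integral formula in (3.5), the two $\Lambda$ terms are at most $C\delta R\rho^4$. They contribute at most $\omega_{ij}$. What remains is
$$\sum_{a<b}\mathbb E\Big[\sigma_{ab}\int_{I_{ab}}w(c)\,dc\Big],\qquad I_{ab}=\{c<\min(c^*,M_E):\ a(c)=a,\ b(c)=b\}.\tag{5.7}$$

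**Step 4: one pair $(a,b)$.** Normalise $X_0=0$, condition on the increments outside $[x_a,x_b]$, and let $z=X_b-X_a$.

Then $I_{ab}=I(z)=I^-\cap(z+I^+)$ for two fixed intervals $I^\pm$. To see this, note that $a(c)=a$ is a condition on $X_0,\dots,X_a$. The condition $c<M_{F_i'}$ follows from it if $p_a\in F'_i$. Otherwise $F'_i$ lies to the left of $p_a$, and this condition again involves only $X_0,\dots,X_a$. The right side is symmetric. In particular $|I(z)\setminus I(z')|\le|z-z'|$.

Also $w(c)=w_z(c)=w_0(c)e^{-\eta z}$. Let $\Psi(z)=\int_{I(z)}w_z\,dc$, and let $z'$ be an independent copy of $z$. Since $\mathbb E\sigma_{ab}=0$,
$$\mathbb E[\sigma_{ab}\Psi]=\tfrac12\,\mathbb E\big[(\sigma_{ab}(z)-\sigma_{ab}(z'))(\Psi(z)-\Psi(z'))\big].$$
We have $|e^{-\eta z}-e^{-\eta z'}|\le\rho|z-z'|(|e^{-\eta z}|+|e^{-\eta z'}|)$. Hence $|\Psi(z)-\Psi(z')|\le\Theta(z,z')+\Theta(z',z)$, where
$$\Theta(z,z')=\int_{I(z)}|w_z(c)|\big(\mathbf 1\{c\notin I(z')\}+\rho|z-z'|\big)dc .$$
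By symmetry, $|\mathbb E[\sigma_{ab}\Psi]|\le\mathbb E\big[(|\sigma_{ab}(z)|+|\sigma_{ab}(z')|)\,\Theta(z,z')\big]$.

Let $\nu$ be the probability measure $e^{c-c^*}dc$ on $(-\infty,c^*)$. Then
$$\Theta(z,z')\le w^*\big[\min(|I_{ab}|,|z-z'|)+\rho|z-z'|\,\nu(I_{ab})\big].$$
Insert (5.6) and average over $z'$ using (3.2). With $\ell=\ell_{ab}$, the $(a,b)$ term of (5.7) has modulus at most
$$C\rho\,\delta^{-1}\ell^{-5/6}\ \mathbb E\Big[w^*(1+Z_{ab})^7\Big(\min(|I_{ab}|,\delta\sqrt\ell)+\delta\sqrt\ell\,\nu(I_{ab})\Big)\Big].\tag{5.8}$$

**Step 5: summing over pairs.** Consider the pairs with $4^{r-1}<\ell_{ab}\le4^r$ and $I_{ab}\neq\emptyset$. The maximiser $x^*$ for $E$ lies in $[x_a,x_b]$, so $Z_{ab}\le4Y_r$. By (5.4),
$$\min(X_a,X_b)\ge M_E-d_r,\qquad d_r=\delta\,4^{2r/3}(1+Y_r).$$
The intervals $\{c<M_E:\ a(c)=a,\ b(c)=b\}$ are disjoint, contain $I_{ab}$, and have upper endpoints $\min(X_a,X_b)$. So all but at most one of them lie in $[M_E-d_r,M_E]$. Summing over these pairs,
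$$\sum\min(|I_{ab}|,2^r\delta)\le d_r+2^r\delta,\qquad\sum\nu(I_{ab})\le1 .$$
By (5.8), Cauchy–Schwarz and Lemma 8, the sum (5.7) has modulus at most
$$C\rho\sum_{r\ge0}4^{-r/6}\,\mathbb E\big[w^*(1+Y_r)^8\big]\le C\rho\,\|w^*\|_2 .$$
This proves (5.5). ∎

## 6. Proofs of the theorems

### 6.1 Two contours

Let $\mathcal C_1=1+e^{\pm i\pi/3}\mathbb R_+$ and $\mathcal C_2=b+e^{\pm i\pi/5}\mathbb R_+$, oriented upwards. The number $\beta=\sup_{\mathcal C_1}(\operatorname{Re}\eta^2+B\operatorname{Re}\eta)$ is finite and positive. Choose $b\ge2$ so large that $\operatorname{Re}\eta^2-B\operatorname{Re}\eta\ge\beta+1$ on $\mathcal C_2$.

Let $\mathcal C(j)$ be $\mathcal C_2$ for $j\ge0$ and $\mathcal C_1$ for $j<0$. Given a block system, define a kernel on $(\mathcal C_1\cup\mathcal C_2)^2$ by
$$\mathbf A^s(\xi,\eta)=\sum_{i\le j}\mathbf 1\{\xi\in\mathcal C(-i),\ \eta\in\mathcal C(j)\}\,A^s_{ij}(\xi,\eta).\tag{6.1}$$

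For $i\le j$ put $N=\max(-i,j)$, which equals $\max(|i|,|j|)$. On $\mathcal C(-i)\times\mathcal C(j)$, an index attaining $N$ contributes at most $-(\beta+1)N$ to the exponent of $\Omega_{ij}$. The other index contributes at most $\beta N$. Thus
$$\Omega_{ij}\le e^{C\rho^2-\max(|i|,|j|)}\quad\text{on }\mathcal C(-i)\times\mathcal C(j),\tag{6.2}$$
which is summable over $i\le j$.

In (2.4) and (2.5), the dependence on each variable is a rational function times a decaying exponential. So the circles can be opened into unbounded contours. After rescaling we take
$$\Sigma_\ell^{\rm out}=\mathcal C_1-\ell/(2m),\qquad\Sigma^{\rm in}_\ell=\mathcal C_2+\ell.\tag{6.3}$$
The variables that occur in $A^\delta_F$ may be placed on either $\mathcal C_1$ or $\mathcal C_2$, with no pole in between.

Expand $\det[A_F^\delta]$ over permutations and insert (5.1). Each variable occurs in exactly one factor $A^\delta_{ij}$. Move it to the contour prescribed by (6.1), and resum. This shows:

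*Formulas (2.4) and (2.5), rescaled by (3.4), hold with $A_F^\delta$ replaced by $\mathbf A^\delta$ and its variables integrated over $\mathcal C_1\cup\mathcal C_2$.*

For compact $E$, the function $A^0_E$ is holomorphic and $O(e^{C_E\rho^2})$ in $\operatorname{Re}\xi,\operatorname{Re}\eta\ge1$. So the same deformation is valid for $s=0$. In particular, the value of the $s=0$ series does not depend on the block system.

### 6.2 Comparing the series

Call a pair of functions $(u^\delta,u^0)$ of $(\xi,\eta)$ on these contours *tame* if
$$|u^0|\le e^{C\rho^2},\qquad|u^\delta|\le e^{CR\rho/\delta},\qquad\text{and}\quad|u^\delta-u^0|\le\delta e^{C\rho^2}\ \text{ for }\rho\le\delta^{-3/4}.\tag{6.4}$$
Products of tame pairs are tame.

On the contours $|1\pm\delta\eta|\ge(1+\delta|\eta|)/C$. Integrating $L_\delta'$ and $Q_\delta'$ along them gives $|L_\delta|\le C|\eta|$ and $|Q_\delta|\le C|\eta|/\delta$. So the pair $e^s_\eta(q^s)/e^s_{-\xi}(q^s)$, $s\in\{\delta,0\}$, is tame whenever $|q^0|\le C$ and $|q^\delta-q^0|\le C\delta$.

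For any chain, $|\Phi_F|\le1$ on the imaginary axes. By Lemma 5(a) and the maximum principle, in unscaled variables with positive real parts,
$$|\Phi_F|\le\Big|\frac{1+\xi}{1-\xi}\cdot\frac{1+\eta}{1-\eta}\Big|^{x_n-x_1}.$$
For the subchains in Proposition 10 the exponent is at most $CR\delta^{-2}$. By (2.2) and the bounds on $L_\delta$ and $Q_\delta$, their rescaled kernels are therefore at most $e^{CR\rho/\delta}$. There are $O(R^2)$ nonzero blocks $A^\delta_{ij}$.

Together with Proposition 10 and (6.2), this shows that $(\mathbf A^\delta,\mathbf A^0)$ is tame. If $H\subset\{|x|\le B\}$, there are boundedly many blocks, and $(A_F^\delta,A_H^0)$ is itself tame.

**Lemma 11.** Let $(u^\delta,u^0)$ be tame and $\tau\in[1/(2B),B]$. Put $\tilde u^s=W_s(\xi)^\tau W_s(\eta)^\tau u^s$. Then
$$|\tilde u^s|\le Ce^{-|\xi|-|\eta|},\qquad|\tilde u^\delta-\tilde u^0|\le C\delta\,e^{-|\xi|-|\eta|}.$$

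*Proof.* On a ray $\eta=\eta_0+re^{i\phi}$ with $|\phi|\in\{\pi/3,\pi/5\}$,
$$\frac d{dr}\log|W_s(\eta)|=\frac{\operatorname{Re}(e^{i\phi}\eta^2)-s^2|\eta|^4\cos\phi}{|1-s^2\eta^2|^2}\le-\frac{|\eta|^2}{C(1+s^2|\eta|^2)}\qquad(r\ge C),$$
because $\cos3\phi<0<\cos\phi$. Hence
$$|W_s(\xi)W_s(\eta)|^\tau\le C\exp\Big(-\frac{\rho^3}{C(1+s^2\rho^2)}\Big).$$
For $\rho\le\delta^{-3/4}$, combine this with (6.4) and $|\log W_\delta-\log W_0|\le C\delta^2\rho^5$.

For $\rho>\delta^{-3/4}$ we have $\rho^3/(1+\delta^2\rho^2)\ge\delta^{-3/2}\rho/2$. So there both $|\tilde u^\delta|$ and $|\tilde u^0|$ are at most $C\delta^2e^{-2\rho}$. ∎

Let $H$ be as in Proposition 10, and start TASEP from its chain.

For Theorem 1, let $G\subset[-B,B]\times[-B,R]$ be compact and nonempty. The rescaled height function lies below $G$ exactly when it lies below a chain $\check G$, where $-\check G$ is the chain of $-G$ for the reflected lattice at time $t$. So Proposition 10 applies to $-G$ as well. In (2.4), absorb half of each weight $W_s^t$ into each of the two determinants.

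For Theorem 2, round each $(x_\ell,a_\ell)$ in the same way to a lattice point $q_\ell$. The condition $D(q_\ell)>k_0$ holds for small $\delta$. In (2.5), absorb $V_1$ into the first determinant.

In both cases Lemma 11 applies to the weighted kernels, and to $V_\ell$ for $\ell\ge2$. The Cauchy matrices have bounded entries and do not depend on $s$. By Hadamard's inequality, the term with index $\mathbf n$ is at most $C^{|\mathbf n|}/(n_1!\cdots n_m!)$.

Interpolate linearly between the functions with $s=0$ and those with $s=\delta$, and differentiate. This produces at most $2|\mathbf n|$ terms, each with an extra factor $C\delta$. Summing over $\mathbf n$,
$$|P^\delta(H)-\mathcal P^0(H)|\le C\delta.\tag{6.5}$$
Here $P^\delta(H)$ is the TASEP probability and $\mathcal P^0(H)$ is the series with $s=0$. The final constraint is suppressed from the notation.

### 6.3 Identifying the limit

We claim that $\mathcal P^0(H)$ is the corresponding probability for the fixed point $\sup_{(x,y)\in H}[y+\mathcal L(x,0;\cdot,\cdot)]$.

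First let $H$ and $G$ be fixed finite sets, and let $\delta\to0$ in (6.5). By [MQR], the claim holds at continuity points of the limiting distribution function. It then holds everywhere, because $\mathcal P^0$ is continuous in the final heights.

For compact $H$ and $G$, take increasing finite subsets with dense unions. The maxima $M_E$ converge almost surely, so the series converge by dominated convergence. By continuity of $\mathcal L$, the events decrease to the event for $H$ and $G$. This proves the claim.

### 6.4 Proof of Theorems 1, 2 and 3

Let $H=\{(x,y):|x|\le R,\ -R\le y\le\mathfrak h_0(x)\}$. For Theorem 1, let $G$ be the part of the closure of the graph of $g$ with $y\le R$. If one of these sets is empty, both truncated probabilities equal 1. By (6.5) and Section 6.3, it suffices to show that truncation changes each probability by $O(\delta)$.

By (Q1) and (Q3), each event is an intersection over pairs $(p,q)$ of an initial point $p=(x,y)$ and a final point $q=(x',y')$. All pairs have $y\le B|x|+C$, $|x'|\le B+1$ and $y'\ge-B-1$. Up to rounding, the pairs we have discarded satisfy
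$$|x|>R,\qquad\text{or}\quad y<-R,\qquad\text{or}\quad y'>R .$$

*The fixed point.* Suppose $\mathfrak C\le R^{3/4}$ in (Q3). Then $y+\mathcal L(x,0;x',t)\le y'$ for every discarded pair. For $|x|>R$ this is because the parabola dominates. For $|x|\le R$ it is because $R^{3/4}\log^2R=o(R)$. The exceptional event has probability at most $Ce^{-R^{9/8}/C}\le C\delta$.

*TASEP.* For lattice points $p,q$, the wedge started at $p$ is above $q$ at time $t$ exactly when a last passage time exceeds the unscaled time. The array has size $U(p-q)\times D(q-p)$. The event is empty if either size is nonpositive. By (Q2) with $w=(1+\delta\eta)/2$ and $z=(1-\delta\xi)/2$, its probability is at most
$$W_\delta(\xi)^tW_\delta(\eta)^t\exp\big[(x-x')(Q_\delta(\xi)-Q_\delta(\eta))+(y-y')(L_\delta(\xi)+L_\delta(\eta))\big].$$
Take $(\xi,\eta)=(1,B+3)$ if $x\ge x'$, and $(B+3,1)$ otherwise. Since probabilities are at most 1, we obtain the bound $Ce^{y-y'-(B+1)|x-x'|}$.

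The lattice has density $\delta^{-3}$. So the sum over all discarded pairs is at most $C\delta^{-6}e^{-R}=C\delta^2$. This proves Theorems 1 and 2. ∎

For Theorem 3, no truncation, rounding or thinning is needed. Each set $E$ that occurs has boundedly many points, and consecutive points, including $(x_\pm,0)$, satisfy $\Delta x\ge1/B$ and $|\Delta y|\le2B$. Lemma 7 gives $\|\sigma_{k,k+1}\|_2\le Cs$. The first formula for $\partial_sT^s_E$ in Step 3 then gives $|\partial_sT^s_E|\le se^{C\rho^2}$.

The exponents of all explicit factors change by $O(\delta^2\rho^5)$ between $s=0$ and $s=\delta$. So the differences in (6.4), Lemma 11 and (6.5) are bounded with $\delta^2$ in place of $\delta$. ∎

### 6.5 The formula of Theorem 4

Let $E_i=\{(x,y):i\le x\le i+1,\ y\le\mathfrak h_0(x)\}$. Let $\mathbf A^0$ be the kernel (6.1) of this block system. It is defined through Brownian motion by (3.3), and the sum converges by (5.3) and (6.2).

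Then $\mathbb P(\mathfrak h(t_\ell,x_\ell)\le a_\ell\ \forall\ell)$ equals the right side of (2.5), with these replacements:

* $A_F$ is replaced by $\mathbf A^0$;
* $\Sigma_1=\mathcal C_1\cup\mathcal C_2$, and the other contours are those of (6.3);
* with $t_0=x_0=a_0=0$,
$$V_\ell=\exp\Big[\tfrac13(t_\ell-t_{\ell-1})(\xi^3+\eta^3)+(x_\ell-x_{\ell-1})(\eta^2-\xi^2)-(a_\ell-a_{\ell-1})(\xi+\eta)\Big].$$

*Proof.* Replace $E_i$ by $E_i\cap\{y\ge-N\}$ for $|i|\le N$, and by $\emptyset$ for $|i|>N$. For this compact initial set the formula holds by Sections 6.1 and 6.3.

Let $N\to\infty$. By (Q3) the events decrease to the desired one. Each $A^0_{ij}$ converges, and (5.3) and (6.2) hold uniformly in $N$. The Hadamard bound of Section 6.2 then gives absolute and dominated convergence of the series. ∎
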